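\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\bl}{bl}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}
\newcommand{\N}{\mathrm N}\newcommand{\C}{\mathrm C}\newcommand{\Z}{\mathrm Z}
\newcommand{\R}{\mathrm R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
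\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fA}{\mathfrak A}\newcommand{\fb}{\mathfrak b}\newcommand{\fd}{\mathfrak d}
\newcommand{\bC}{\mathbf C}\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}
\newcommand{\w}{\widetilde}\newcommand{\wh}{\widehat}\newcommand{\eps}{\varepsilon}

\title[The Alperin--McKay conjecture for $\ell\geq5$]{The Alperin--McKay conjecture for primes greater than three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Alperin--McKay conjecture for all finite groups and all primes $\ell\geq5$. The proof uses the classification of finite simple groups and the recent proof of the blockwise Alperin weight conjecture. For blocks of groups of Lie type with non-abelian defect groups, the latter is applied at an auxiliary prime different from $\ell$.
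\end{abstract}
\maketitle

\section{Introduction}
The Alperin--McKay conjecture asserts that an $\ell$-block of a finite group and its Brauer correspondent have equally many irreducible characters of height zero. Sp\"ath \cite{Sp} reduced it to the inductive AM-condition on finite simple groups. Cabanes and Sp\"ath \cite{CS15} checked that condition for blocks of maximal defect in type $\mathsf A$. For $\ell\geq5$ it has since been obtained for all blocks in type $\mathsf A$ \cite{BS,Ru2}, and in types $\mathsf B$ and $\mathsf C$ over fields of odd order \cite{BR}. The conjecture is known for $\ell=2$ \cite{Ru3}, and its block-free form, the McKay conjecture, is known for all primes \cite{CS26}. To our knowledge the block form has not been proved for any odd prime. Our main result is the following.

\begin{theorem}\label{main}
Let $\ell\geq5$ be a prime, $X$ a finite group, $B$ an $\ell$-block of $X$ with defect group $D$, and $b$ its Brauer correspondent in $\N_X(D)$. Then $|\Irr_0(B)|=|\Irr_0(b)|$.
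\end{theorem}

By \cite{Ku} and \cite{GMRS}, this implies Olsson's conjecture $|\Irr_0(B)|\leq|D:[D,D]|$ for $\ell\geq5$. The prime $3$ remains open: our arguments use the structure of centralizers and of outer automorphism groups in ways that fail there.

The proof depends on the preprint \cite{OA}, which establishes the blockwise Alperin weight conjecture (Theorem~\ref{AWC} below). For blocks with abelian defect groups, that conjecture is known to imply the Alperin--McKay conjecture, by \cite{KR} and \cite{KM}. In general it gives no direct information on heights. Our main idea is to use it at another prime.

Let $G$ be a group of Lie type over $\mathbb F_q$ and $e$ the order of $q$ modulo $\ell$. The $\ell$-defect of a character is governed by the cyclotomic factors $\Phi_{e\ell^i}$ of its degree, as in \cite{BMM,Ma}. Given a block with non-abelian defect group $D$, we take the largest $m=e\ell^k$ that is relevant to it, and a primitive prime divisor $r$ of $q^m-1$. The characters of height zero then form a union of series coming from $r$-blocks with abelian defect groups. These series are attached to a $\Phi_m$-torus, whose Sylow $\ell$-subgroup $U$ lies in $\Z(D)$. The same $r$-local data describe the characters of height zero for $\N_G(U)$. So the weight conjecture at $r$ compares $G$ with $\N_G(U)$, and it also supplies the Clifford theory that we need. What comes out is a numerical substitute for the inductive AM-condition; we do not prove that condition itself.

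Section~\ref{s2} introduces the traces that record this Clifford theory. In Section~\ref{s3} we state the numerical condition and prove a reduction theorem for it. Section~\ref{s4} treats the series for the prime $r$, and Section~\ref{s5} relates them to $\ell$-heights. Section~\ref{s6} deals with $\mathsf E_8$ at $\ell=5$ and with non-commuting automorphisms, and ends the proof.

\section{Traces of commuting automorphisms}\label{s2}
In this section we attach a number to a set of characters and two automorphisms, and we show that the weight conjecture controls this number for blocks with abelian defect groups.

\subsection{Notation}
For characters and blocks we follow \cite{Na}. Let $\cO$ be the valuation ring of $\overline{\mathbb Q}_\ell\cong\mathbb C$. We view an $\ell$-block $B$ as an $\cO$-algebra with identity $1_B$. For a prime $\pi$, the $\pi$-block containing $\chi$ is $\bl_\pi(\chi)$. If $H\lhd K$ and $\cY\subseteq\Irr(H)$, then $\Irr(K\mid\cY)$ is the set of irreducible characters lying over a member of $\cY$. We write $[x,y]=xyx^{-1}y^{-1}$, and $\cX^{x,y}$ for the set of elements of $\cX$ fixed by $x$ and $y$. We often use that all characters in a block with abelian defect groups have height zero \cite{KM}.

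\subsection{Couples}
Let $K$ be a finite subgroup of a group $\Gamma$. A {\bf couple over $K$} is a pair $(x,y)$ of elements of $\N_\Gamma(K)$ with $[x,y]\in K$. If $\alpha,\beta\in\Aut(K)$ and $n\in K$ induces $[\alpha,\beta]$, then a suitable group $(K\rtimes\ZZ)\rtimes\ZZ$ contains a couple that induces $\alpha,\beta$ and has commutator $n$.

Let $\theta\in\Irr(K)^{x,y}$ be afforded by $\rho$. Choose $P_x$ with $P_x\rho(g)P_x^{-1}=\rho(xgx^{-1})$, and $P_y$ likewise. Define a scalar by
\begin{equation}\label{pairing}
[P_x,P_y]=\langle x,y\rangle_\theta\,\rho([x,y]).
\end{equation}
This is the usual commutator form of the Clifford cocycle of $\theta$. It depends only on $xK$ and $yK$, and it is alternating and bimultiplicative on abelian subgroups of $\N_\Gamma(K)_\theta/K$. For $\cX\subseteq\Irr(K)$ put
\[\tau(\cX;x,y)=\sum_{\theta\in\cX^{x,y}}\langle x,y\rangle_\theta .\]
Both quantities are invariant under a {\bf change of basis}, that is, under the action of $\mathrm{SL}_2(\ZZ)$ on $(xK,yK)$. For $x=y=1$ the next formula is a form of Gallagher's theorem \cite{Ga}.

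\begin{lem}\label{gauge}
Let $(x,y)$ be a couple over $K$ normalizing $H\lhd K$ and stabilizing $\cY\subseteq\Irr(H)$. Assume that any two $K$-conjugates of $\cY$ are equal or disjoint. Then
\[\tau(\Irr(K\mid\cY);x,y)=\frac1{|K_\cY:H|}\sum\tau(\cY;x',y'),\]
the sum being over the couples over $H$ in $xK_\cY/H\times yK_\cY/H$.
\end{lem}
\begin{proof}
Let $Z_x(K)$ be the centralizer of $K$ in $\mathbb C[Kx]$, and $e_\theta$ the central idempotent of $\theta$. Then $Z_x(K)e_\theta$ is zero unless $x$ fixes $\theta$, in which case it is the line spanned by $P_x^{-1}x$. If $y$ also fixes $\theta$, it acts on this line by $\langle x,y\rangle_\theta$. So the left side is the trace of $y$ on $\bigoplus_{\theta\in\Irr(K\mid\cY)}Z_x(K)e_\theta$. Multiplication by $\sum_{\psi\in\cY}e_\psi$ identifies this space with the $K_\cY$-fixed points in $\bigoplus_{x'\in xK_\cY/H}\bigoplus_{\psi\in\cY}Z_{x'}(H)e_\psi$. Now average over $K_\cY/H$.
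\end{proof}

\subsection{A consequence of the weight conjecture}
\begin{theorem}[\cite{OA}]\label{AWC}
For every prime $\pi$ and every $\pi$-block $\fb$ of a finite group, the number of irreducible Brauer characters in $\fb$ is the number of conjugacy classes of $\fb$-weights.
\end{theorem}

It follows that $|\Irr(\fb)|$ depends only on the fusion system of $\fb$ and its K\"ulshammer--Puig classes; see \cite[\S1]{KLLS}.

\begin{prop}\label{abel}
Let $\pi$ be a prime, $\fb$ a $\pi$-block of $K$ with abelian defect group $Q$, and $\fb'$ its Brauer correspondent in $\N_K(Q)$. If $(x,y)$ is a couple over $K$ stabilizing $\fb$ and $Q$, then $\tau(\Irr(\fb);x,y)=\tau(\Irr(\fb');x,y)$.
\end{prop}
\begin{proof}
We first show that for every finite group $A\rhd K$ stabilizing $\fb$,
\begin{equation}\label{count}
|\Irr(A\mid\Irr(\fb))|=|\Irr(\N_A(Q)\mid\Irr(\fb'))|.
\end{equation}
Take a block of $A$ covering $\fb$, with fusion system $\mathcal F$ on a defect group meeting $K$ in $Q$. Then $Q$ is abelian and strongly closed, hence normal in $\mathcal F$ \cite[I.4.7]{AKO}. So the Harris--Kn\"orr correspondent in $\N_A(Q)$ also has fusion system $\mathcal F$. On centric subgroups containing $Q$ the two blocks have the same K\"ulshammer--Puig classes, since the Brauer pairs and their normalizers are the same. If $P$ is any centric subgroup, the stabilizer of $P$ in $\Aut_{\mathcal F}(PQ)$ maps onto $\Aut_{\mathcal F}(P)$ with kernel a $\pi$-group. By \cite[8.14.5]{Li} the class at $P$ is therefore determined by the class at $PQ$. The two blocks thus have equally many characters, and \eqref{count} follows.

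We may assume that $\Gamma/K\cong\ZZ^2$ has basis $x,y$. Choose $n\geq1$ with $x^n,y^n$ central. Put $A=\Gamma/\langle x^n,y^n\rangle$ and $V=A/K=(\ZZ/n)^2$. Let $\wh A$ be the fibre product over $V$ of $A$ and the Heisenberg group, whose centre is $Z=\ZZ/n$ and whose commutator map is the determinant.

For $\nu\in\Irr(Z)$ consider the number of characters of $\wh A$ over $\Irr(\fb)\times\nu$, minus the number of characters of $\N_{\wh A}(Q)$ over $\Irr(\fb')\times\nu$. By Galois conjugation this difference depends only on $\nu_{\pi'}$ and the order of $\nu_\pi$. Apply \eqref{count} to $K\times Z/Z_0\lhd\wh A/Z_0$ for all $\pi$-subgroups $Z_0\leq Z$. This shows that the difference is zero for every $\nu$. By Lemma~\ref{gauge},
\[\sum_{a,b\in V}\nu(\det(a,b))^{-1}\bigl(\tau(\Irr(\fb);a,b)-\tau(\Irr(\fb');a,b)\bigr)=0 .\]
By Fourier inversion, the differences with $\det(a,b)=1$ add up to zero. They are all equal, because $\mathrm{SL}_2(\ZZ)$ maps onto $\mathrm{SL}_2(\ZZ/n)$.
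\end{proof}

\section{A numerical inductive condition}\label{s3}
Here we state a condition on quasi-simple groups that involves only traces, and show that it can replace the inductive AM-condition in Sp\"ath's reduction.

\subsection{Matched units}\label{matched}
Let $B$ be an $\ell$-block of $K$ with defect group $D$. Let $\N_K(D)\leq K'\leq K$, and let $B'$ be the Brauer correspondent of $B$ in $K'$. We recall a construction of Dade \cite{Da}.

Suppose that $A\rhd K$ is finite, that $A$ stabilizes $B$, and that $\N_A(D)$ normalizes $K'$. Put $A'=K'\N_A(D)$. Let $\cC$ be the centralizer of $K$ in $\cO A1_B$, and $\cC'$ that of $K'$ in $\cO A'1_{B'}$. These algebras are graded by $A/K$, with local $1$-components $\Z(B)$ and $\Z(B')$. They consist of relative traces from $D$. So the Brauer morphism $\Br_D$ maps both onto the same graded algebra
\[\operatorname{Tr}_D^{\N_K(D)}\bigl(\Fl\C_A(D)\Br_D(1_B)\bigr),\]
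and a homogeneous element is invertible if and only if its image is. Homogeneous units of $\cC$ and $\cC'$ are {\bf matched} if they have the same image.

Suppose that $A/K$ is an $\ell'$-group. Then $1+J(\Z(B))$ is uniquely divisible by $|A/K|$. Hence the homogeneous units of finite $\ell'$-order form a group, which meets every component of $\cC$ containing a unit. Matching is an isomorphism from this group to the corresponding one for $\cC'$.

Now let $\cA$ be the stabilizer of $B$, $D$ and $K'$ in $\Aut(K)$, and take $A=K\rtimes\cA$. Let $\cI\lhd\cA$ consist of the elements inducing inner automorphisms of the algebra $B$, or equivalently of $B'$. A {\bf matched pair for $\alpha\in\cI$} is a pair $(w,w')\in B^\times\times B'^\times$ of units inducing $\alpha$, such that $w^{-1}\alpha$ and $w'^{-1}\alpha$ are matched. Matched pairs are preserved by products, by $\cA$ and by tensor products. For $\alpha=1$ they satisfy $\lambda_B(w)=\lambda_{B'}(w')$.

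Let $\alpha,\beta\in\cA$ with $[\alpha,\beta]\in\cI$, and choose a matched pair $(w,w')$ for $[\alpha,\beta]$. Let $\theta\in\Irr(B)\sqcup\Irr(B')$ be fixed by $\alpha$ and $\beta$. As in \eqref{pairing}, $[P_\alpha,P_\beta]$ is a scalar multiple of $\rho(w)$, respectively $\rho(w')$. Taking determinants shows that the scalar lies in $\cO^\times$. Let $\eps_\theta(\alpha,\beta)$ be the root of unity of $\ell'$-order congruent to it. Another matched pair changes all $\eps_\theta(\alpha,\beta)$ by the same factor.

We need a cohomological description of the ratios. Let $Y\to\cA/\cI$ be a homomorphism, with lifts $\dot a\in\cA$ of the elements $a\in Y$. Choose matched pairs $(w_{a,b},w'_{a,b})$ for $\dot a\,\dot b\,\dot{(ab)}{}^{-1}$. For a $Y$-fixed $\theta$, choose intertwiners $P_a$ with determinant in $\cO^\times$ and write
\[P_aP_b=\gamma_\theta(a,b)\,\rho(w_{a,b})P_{ab},\]
with $w'_{a,b}$ in place of $w_{a,b}$ if $\theta\in\Irr(B')$. The coboundary of $\gamma_\theta$ is given by the action of matched pairs for the identity, so its reduction is independent of $\theta$. For two $Y$-fixed characters $\theta,\eta$, the reduction of $\gamma_\theta/\gamma_\eta$ therefore defines a class
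\[c(\theta,\eta)\in H^2(Y,\Fl^\times),\]
independent of all choices. For commuting $a,b$, its commutator form is the reduction of $\eps_\theta(\dot a,\dot b)/\eps_\eta(\dot a,\dot b)$.

\begin{defi}
Let $G$ be quasi-simple and $B$ an $\ell$-block of $G$ with non-central defect group $D$. We say that $B$ satisfies the {\bf trace condition} if there is an $\Aut(G)_{B,D}$-stable subgroup $N$ with $\N_G(D)\leq N\lneq G$ such that, for $K=G$, $K'=N$ and all $\alpha,\beta\in\cA$ with $[\alpha,\beta]\in\cI$,
\begin{equation}\label{TC}
\sum_{\theta\in\Irr_0(B)^{\alpha,\beta}}\eps_\theta(\alpha,\beta)=\sum_{\theta\in\Irr_0(B')^{\alpha,\beta}}\eps_\theta(\alpha,\beta).
\end{equation}
\end{defi}

By the description of the ratios, the validity of \eqref{TC} depends only on $\alpha\cI$ and $\beta\cI$. If $\Out(G)$ is cyclic, \eqref{TC} just compares numbers of fixed points.

\subsection{The reduction theorem}
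Consider the following property of a simple group $S$.
\begin{itemize}
\item[$(*)$] The Schur multiplier of $S$ is an $\ell'$-group, and $\Out(S)$ is the direct product of a cyclic $\ell$-group and an $\ell'$-group.
\end{itemize}
Under $(*)$, blocks of quasi-simple covers of $S$ can be identified with blocks of its universal covering group.

\begin{theorem}\label{red}
Assume that every non-abelian simple group $S$ of order divisible by $\ell$ has one of the following properties.
\begin{enumerate}
\item It satisfies the inductive AM-condition \cite[7.2]{Sp} for $\ell$.
\item It satisfies $(*)$, and all $\ell$-blocks of non-central defect of its universal covering group satisfy the trace condition.
\end{enumerate}
Then the Alperin--McKay conjecture holds for $\ell$.
\end{theorem}
\begin{proof}
Let the block $\wh B$ of $X$, with defect group $\wh D$, be a counterexample with $|X:\Z(X)|$ minimal.

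\smallskip\noindent{\it Step 1: the structure of $X$.}
By \cite[Proposition~9]{Mu}, $\wh B$ covers an $X$-stable block of every normal subgroup, and $X=K\N_X(\wh D)$ for every non-central $K\lhd X$. By \cite[6.6]{Sp}, $K\cap\wh D$ is then not central in $X$. So the Fitting subgroup of $X$ is central. We take for $K$ the product of a conjugacy class of components $K_1,\dots,K_n$, with simple quotient $S$. Case (a) is excluded by \cite[7.9]{Sp} and the proof of \cite[Theorem~C]{Sp}, so (b) holds.

Let $B$ be the block of $K$ covered by $\wh B$, with defect group $D=K\cap\wh D$. Then $B=\bigotimes B_i$ and $D=\prod D_i$, with $D_i$ non-central in $K_i$. The group $\C_X(K)$ is central, since otherwise $X=\C_X(K)\N_X(\wh D)$ would normalize $D$.

Let $L\leq L_1$ be normal subgroups of $X$ containing $\wh D$. If the block of $L$ under $\wh B$ is covered by only one block of $L_1$, then $L_1/L$ is an $\ell'$-group by \cite[9.17]{Na}. This applies to $L=K\wh D\C_X(\wh D)$ and $L_1=X$. As $\C_X(\wh D)$ normalizes each $K_i$ and $\Out(S)$ is solvable, $X/K\wh D$ is $\ell$-solvable. By the same remark and \cite[9.6]{Na}, none of its chief factors is an $\ell$-group. Thus
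\[X/K=\overline D\rtimes H/K,\qquad \overline D=K\wh D/K,\qquad \ell\nmid|H:K|.\]
Let $J/K=\C_{H/K}(\overline D)$. Then $J\lhd X$ and $\C_X(\wh D)\leq J\wh D$. So $\wh B$ is the only block covering its block of $J$, and $1_{\wh B}\in\cO J$.

Let $N_1<K_1$ be given by the trace condition. Let $K'$ be the product of its $\N_X(D)$-conjugates $N_i<K_i$, and put $X'=K'\N_X(D)$. This is a proper subgroup containing $\N_X(\wh D)$. By minimality, it suffices to show that $|\Irr_0(\wh B)|=|\Irr_0(\wh B')|$ for the Brauer correspondent $\wh B'$ in $X'$.

\smallskip\noindent{\it Step 2: a formula for both sides.}
Apply \ref{matched} with $A=J$. The homogeneous units of finite $\ell'$-order span a subalgebra that maps onto $\cC/J(\cC)$. By lifting idempotents, it contains the central idempotents of $\cC$. Hence
\[1_{\wh B}=\sum_{c\in J/K}a_cu_c,\]
where $a_c\in\cO$, and $u_c$ is such a unit of degree $c$ whenever $a_c\neq0$. The matched units give a central idempotent $\sum a_cu'_c$ of $\cO X'1_{B'}$ with the same image under $\Br_D$. By the Harris--Kn\"orr theorem it is $1_{\wh B'}$.

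Every $\wh D$-fixed $\theta=\bigotimes\theta_i\in\Irr(B)$ extends to $K\wh D$. Indeed, let $E_i\leq\Aut(K_i)$ be induced by $\N_{\wh D}(K_i)$. By $(*)$, the group $(K_i\rtimes E_i)/\mathrm O_\ell(K_i\rtimes E_i)$ contains $K_i$ with cyclic quotient, so $\theta_i$ extends to it. Tensor induction from one component in each $\wh D$-orbit extends $\theta$ to $K\rtimes\wh D$. This extension is trivial on the kernel of $K\rtimes\wh D\to K\wh D$, which is an $\ell$-group centralizing $K$. The same argument applies to $K'$.

Since $|X:\wh D|_\ell=|K:D|_\ell$, the set $\Irr_0(\wh B)$ consists of the characters of $\wh B$ lying over the set $\cY$ of extensions to $K\wh D$ of members of $\Irr_0(B)$. Its size is the trace of $1_{\wh B}$ on the $X$-fixed points in
\[\bigoplus_{x\in H/K}\ \bigoplus_{\psi\in\cY}Z_x(K\wh D)e_\psi .\]
We average over $y\in H/K$ as in Lemma~\ref{gauge}, with representatives $x,y\in\N_H(D)$. On the $x$-summand only the term $a_cu_c$ with $c=[x,y]K$ contributes. Suppose that $a_c\neq0$ and that $\psi\in\cY^{x,y}$ extends $\theta$. The map $v\mapsto u_c\,yvy^{-1}$ acts on $Z_x(K\wh D)e_\psi$ by the scalar $[P_x,P_y]\rho(w)^{-1}$, where $w=[x,y]u_c^{-1}\in B^\times$.

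This scalar is the product of $u_c$ and a commutator of homogeneous units in a twisted group algebra of the $\ell'$-group $H_\theta/K$. So it has finite $\ell'$-order, and it equals $\eps_\theta(x,y)$ for the matched pair $(w,[x,y]u_c'^{-1})$. By Glauberman's lemma, each $\theta\in\Irr_0(B)$ fixed by $\wh D$, $x$ and $y$ has exactly $n_{x,y}$ extensions fixed by $x$ and $y$, where $n_{x,y}$ is the number of linear characters of $\overline D$ fixed by $x$ and $y$. Therefore
\begin{equation}\label{k0}
|\Irr_0(\wh B)|=\frac1{|H:K|}\sum_{x,y\in H/K}a_{[x,y]}\,n_{x,y}\sum_{\theta\in\Irr_0(B)^{\wh D,x,y}}\eps_\theta(x,y),
\end{equation}
where only terms with $[x,y]\in J$ and $a_{[x,y]}\neq0$ occur. The same formula, with $B'$ in place of $B$, gives $|\Irr_0(\wh B')|$.

\smallskip\noindent{\it Step 3: the inner sums agree.}
Fix a term of \eqref{k0}. Let $Y=\overline D\rtimes\ZZ^2$, with the generators of $\ZZ^2$ acting as $x$ and $y$. It maps to $\cA/\cI$. An element of $\cI$ centralizes $D$ up to an inner automorphism of $K$, so it normalizes each $K_i$. By the Krull--Schmidt theorem for bimodules it acts as an inner automorphism on each $B_i$. We may thus take all matched pairs to be tensor products. Both inner sums then factor over the $Y$-orbits on $\{1,\dots,n\}$, and it suffices to treat one orbit $\Omega$, say that of $1$. Its $Y$-fixed characters $\theta$ correspond to the characters $\theta_1$ fixed by the stabilizer $Y_1$.

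Choose the intertwiners factor by factor. Then $\gamma_\theta/\gamma_\eta$ is a product of terms indexed by $\Omega$. Their reductions form a $2$-cocycle with values in the coinduced module $(\Fl^\times)^\Omega$, and Shapiro's isomorphism sends its class to $c(\theta_1,\eta_1)$. Hence
\[c(\theta,\eta)=\operatorname{cor}_{Y_1}^Y c(\theta_1,\eta_1).\]
Both $Y$ and $Y_1$ are extensions of a lattice of rank two by a finite $\ell$-group. Their second cohomology groups are identified with $\Fl^\times$ by the commutator form on oriented bases of the lattices. Restriction is then the power map by the index of the lattices, and it is onto. Since $\operatorname{cor}\circ\operatorname{res}$ is the power map by $|Y:Y_1|$, corestriction is the power map by $\ell^j=|\overline D:\overline D\cap Y_1|$.

By $(*)$, the image of $Y_1$ in the group $\cA/\cI$ belonging to $K_1$ is $\langle d\rangle\times\langle a,b\rangle$. Here $d$ is an $\ell$-element, and $a,b$ are commuting $\ell'$-elements coming from an oriented basis. Let $\alpha,\beta$ be lifts of $da,b$. The $Y_1$-fixed characters are those fixed by $\alpha$ and $\beta$, and we have shown that
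\[\eps_\theta(x,y)=\kappa\,\eps_{\theta_1}(\alpha,\beta)^{\ell^j},\]
with one constant $\kappa$ for the characters of both blocks. So the required equality is a Galois conjugate of \eqref{TC}.
\end{proof}

\subsection{Checking the trace condition}
Let $G$ be quasi-simple with $G/\Z(G)$ satisfying $(*)$, and let $B$, $D$, $N$, $\alpha$, $\beta$ be as in the definition.

\begin{lem}\label{crit}
Let $G\lhd J$ with $J/G$ an $\ell'$-group stabilizing $B$. Let $B_J$ be a block of $J$ such that multiplication by $1_{B_J}$ is an isomorphism $B\to B_J$. Let $B'_J$ be its Brauer correspondent in $N\N_J(D)$. Let $(x,y)$ be a couple over $J$ that stabilizes $G$ and $B_J$ and induces $\alpha,\beta$. If $\tau(\Irr_0(B_J);x,y)=\tau(\Irr_0(B'_J);x,y)$, then \eqref{TC} holds.
\end{lem}
\begin{proof}
For $j\in\N_J(D)$ let $w_j\in B$ correspond to $j1_{B_J}$. The elements $u_j=w_j^{-1}j$ form a copy of $J/G$ in $\cC^\times$, and $1_{B_J}$ is their average. So $1_{B'_J}$ is the average of the matched units $u'_j$. Hence $B'\cong B'_J$, and $j$ corresponds to a unit $w_j'$ such that $(w_j,w_j')$ is a matched pair. Take $j=[x,y]$. It remains to see that each $\langle x,y\rangle_\theta$ has $\ell'$-order.

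By $(*)$, after a change of basis $x^n=gc$ with $\ell\nmid n$, $g\in G$ and $c$ centralizing $G$. We can take $P_c=1$, so $\langle x,y\rangle_\theta^n=\rho([c,y])^{-1}$. Now $[c,y]$ lies in the $\ell'$-group $\C_J(G)$.
\end{proof}

\begin{prop}\label{abelTC}
If $D$ is abelian, then $B$ satisfies the trace condition with $N=\N_G(D)$.
\end{prop}
\begin{proof}
We may assume that $G$ embeds in $B^\times$. Let $I\leq\Aut(G)$ be generated by $\Inn(G)$ and the $\langle\alpha,\beta\rangle$-conjugates of $[\alpha,\beta]$. By $(*)$, $I/\Inn(G)$ is an $\ell'$-group. Modulo $G$, the units of $B$ inducing elements of $I$ form a central extension of $I/\Inn(G)$ by $\Z(B)^\times/\Z(G)$. Its elements of finite $\ell'$-order form a locally finite group that maps onto $I/\Inn(G)$.

So we can choose a unit $w$ inducing $[\alpha,\beta]$ such that $G$ and the $\langle\alpha,\beta\rangle$-conjugates of $w$ generate a finite group $J\leq B^\times$ with $\ell\nmid|J:G|$. The surjection $\cO J\to B$ defines a block $B_J\cong B$, stable under $\alpha$ and $\beta$. There is a couple over $J$ that induces $\alpha,\beta$ and has commutator $w$. Now apply Proposition~\ref{abel}, \cite{KM} and Lemma~\ref{crit}.
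\end{proof}

\section{Series for an auxiliary prime}\label{s4}
In this section we refine Proposition~\ref{abel} for groups of Lie type, passing from whole blocks to single series.

\subsection{Setting}
From now on $\ell\geq5$, and $q$ is a power of a prime $p\neq\ell$. Let $\bG$ be simple and simply connected, of type $\mathsf B_n$, $\mathsf C_n$, $\mathsf D_n$ ($n\geq5$) or $\mathsf E_n$, with a Frobenius endomorphism $F$ over $\mathbb F_q$. In type $\mathsf E_n$ we assume $q>2$. For use in \ref{noncomm} we also allow $\bG=\mathrm{GSpin}_{2n}\times\mathbb G_{\mathrm m}$, with $q$ odd, $n\geq5$ and split connected centre. This group has the involution
\[\iota(g,z)=(g,z^{-1}\mathrm n(g)),\]
where $\mathrm n\colon\mathrm{GSpin}_{2n}\to\mathbb G_{\mathrm m}$ is the quotient by $\mathrm{Spin}_{2n}$.

Let $\fA$ be the group of abstract automorphisms of $\bG$ generated by the inner and graph automorphisms, the standard Frobenius map $F_p$, and $\iota$ when it is defined. Let $\deg\colon\fA\to\ZZ$ give the exponent of $F_p$. Commutators in $\fA$, and squares of elements of degree zero, are inner. A couple is {\bf admissible} if it lies in a group $\Gamma\rhd G$ with a homomorphism $\Gamma\to\C_\fA(F)$ that induces the action of $\Gamma$ on $G=\bG^F$ and sends each $g\in G$ to conjugation by $g$.

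Bold letters denote algebraic groups, $F$-stable unless they are unipotent radicals, and light letters denote their groups of fixed points. Throughout, $\bK$ is a Levi subgroup of $\bG$, or of a subgroup of type $\mathsf A_4\mathsf A_4$ in $\mathsf E_8$. We regard $\bK^*$ as a subgroup of $\bG^*$. The Mackey formula holds \cite{BM}, so Lusztig induction is independent of the parabolic subgroup and is compatible with $\C_\fA(F)$.

Let $e$ be the order of $q$ modulo $\ell$. Fix $k\geq1$ and put $m=e\ell^k$. By Zsigmondy's theorem there is a prime $r$ modulo which $q$ has order $m$. Then $r>m\geq\ell$ and $r\geq11$, and $r\nmid|\Z(G)|$.

Let $\pi\in\{\ell,r\}$, with $\pi\neq5$ in type $\mathsf E_8$, and let $d$ be the order of $q$ modulo $\pi$. The following facts hold in $\bK$, in $\bK^*$ and in their connected centralizers of semisimple elements; see \cite[Chapter~13]{CE04}.
\begin{itemize}
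\item[(L1)] The centralizer of an abelian $\pi$-group $Q$ of rational points is a Levi subgroup whose connected centre contains $Q$. We call such Levi subgroups {\bf $\pi$-local}.
\item[(L2)] They are the centralizers of the tori whose order polynomial is a product of factors $\Phi_{d\pi^i}$, $i\geq0$. In particular, this class is stable under duality.
\item[(L3)] An elementary abelian $Q$ lies in the Sylow $\Phi_d$-torus of the centre of its centralizer.
\end{itemize}
For (L3), write $F=q\phi$ on a maximal torus containing $Q$. Then $\phi^{2d}$ lies in the Weyl group of $\bG$ and centralizes $Q$. So it is trivial on the centre of the centralizer of $Q$ in $\bG$ or $\bG^*$, whose order thus has no factor $\Phi_{d\pi^i}$ with $i>0$.

For a $\pi$-element $t\in K^*$, let $\bK(t)$ be a Levi subgroup dual to $\C_{\bK^*}(t)$, and $\hat t$ the associated linear character. The map $\xi\mapsto\pm\R_{\bK(t)}^\bK(\hat t\xi)$ is a bijection from $\cE(K(t),\pi')$ onto the union of the Lusztig series whose label has $\pi$-part conjugate to $t$. As $\C_{\bK^*}(t)$ is connected, the stabilizer of $(\bK(t),\hat t)$ in $K$ is $K(t)$.

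The next lemma is a variant of \cite[2.5 and 2.8]{CE99}. It and Lemma~\ref{series} do not use (L3), and they also hold for a regular embedding $\w\bK$ of $\bK$.

\begin{lem}\label{blocks}
Let $\bL\leq\bK$ be $\pi$-local and $\mu\in\Irr(L)$. Every constituent $\chi$ of $\R_\bL^\bK(\mu)$ lies in $\bl_\pi(\mu)^K$.
\end{lem}
\begin{proof}
First let $\mu\in\cE(L,\pi')$. By transitivity we may assume that $\bL=\C_\bK(z)$ for a $\pi$-element $z$. For $\pi'$-elements $v\in L$ the character formula gives
\[\chi(zv)={}^*\R^\bK_\bL(\chi)(zv)={}^*\R^\bK_\bL(\chi)(v).\]
The members of $\cE(L,\pi')$ are linearly independent on $\pi'$-elements \cite[14.4]{CE04}. So Brauer's second main theorem gives the claim.

In general write $\mu=\pm\R_{\bL(t)}^\bL(\hat t\eta)$, with $\bL(t)\leq\bK(t)$. Then $\chi=\pm\R^\bK_{\bK(t)}(\hat t\xi)$ for a constituent $\xi$ of $\R_{\bL(t)}^{\bK(t)}(\eta)$. On $\pi'$-elements $\chi$ agrees with $\pm\R^\bK_{\bK(t)}(\xi)$. By the first case $\bl_\pi(\chi)=\bl_\pi(\xi)^K=\bl_\pi(\eta)^K$, and likewise $\bl_\pi(\mu)=\bl_\pi(\eta)^L$.
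\end{proof}

\subsection{Pairs and their series}
\begin{defi}
An {\bf $r$-pair} of $\bK$ is a pair $(\bM,\mu)$ such that $\bM$ is an $r$-local Levi subgroup, $\N_K(\bM,\mu)/M$ is an $r'$-group, and $\mu=\hat t\zeta$ with
\[t\in\Z(\bM^*)^F_r,\qquad\zeta\in\cE(M,r'),\qquad\zeta(1)_r=|M:\Z(\bM)^F|_r.\]
Its {\bf series} $\cE(K,(\bM,\mu))$ is the set of constituents of $\R_\bM^\bK(\mu)$.
\end{defi}

Choose $\bK(t)\geq\bM$ and put $Q=\Z(\bM)^F_r$. Then $\N_K(\bM,\mu)=\N_{K(t)}(Q,\zeta)$. Hence $(Q,\bl_r(\zeta))$ is a maximal Brauer pair of the block $\fb=\bl_r(\zeta)^{K(t)}$, with canonical character $\zeta$.

\begin{lem}\label{series}
The series of $(\bM,\mu)$ consists of the characters $\pm\R_{\bK(t)}^\bK(\hat t\xi)$ with $\xi\in\Irr(\fb)\cap\cE(K(t),r')$. Non-conjugate $r$-pairs have disjoint series.
\end{lem}
\begin{proof}
For the first claim we may assume $t=1$. One inclusion is Lemma~\ref{blocks}. Conversely, $\xi$ has height zero. So it is non-zero, modulo a prime over $r$, on an element $v\in\C_K(Q)=M$ of a defect class. Applying the character formula to successive generators of $Q$ gives ${}^*\R_\bM^\bK(\xi)(v)\equiv\xi(v)$. Thus ${}^*\R_\bM^\bK(\xi)\neq0$. Its constituents are trivial on $Q$ and lie in blocks inducing $\fb$. They are therefore $\N_K(Q)$-conjugate to $\zeta$, so $\zeta$ occurs.

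A character in the series determines $(\bK(t),\hat t,\fb)$ up to conjugacy. The second claim follows from the conjugacy of maximal Brauer pairs.
\end{proof}

The variety used in the next proof adapts Ruhstorfer's use of restriction of scalars in \cite{Ru1}.

\begin{lem}\label{jordan}
Let $t\in K^*$ be an $r$-element and $\bL=\bK(t)$. Let $(x,y)$ be an admissible couple over $L$ stabilizing $\bK$, $\bL$ and $\hat t$.
\begin{enumerate}
\item We have $\hat t([x,y])=1$.
\item If $\psi\in\hat t\cE(L,r')$ is fixed by $x$ and $y$, and $\chi=\pm\R_\bL^\bK(\psi)\in\Irr(K)$, then $\langle x,y\rangle_\chi=\langle x,y\rangle_\psi$.
\end{enumerate}
\end{lem}
\begin{proof}
View $t$ as an element of $X(\bL)\otimes\mathbb Q_r/\ZZ_r$, where $X(\cdot)$ is the lattice of rational characters. The coroots of $\bG$ that kill $t$ define a Levi subgroup $\bG(t)$ with $\bK\cap\bG(t)=\bL$, and $t\in X(\bG(t))\otimes\mathbb Q_r/\ZZ_r$ by (L1). The pair $(\bG(t),t)$ is stable under $x$, $y$ and $F$. Its stabilizer in $\bG$ is $\bG(t)$.

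(a) After a change of basis, $\deg x=0$. Then $x^2$ acts as an element of $\bG_{\mathrm{ad}}^F$. So $x^{24}=gc$ with $g\in G$ and $c$ acting trivially, and necessarily $g\in G(t)$. Viewing $\hat t$ as a character of $G(t)$, we get $\hat t([x,y])^{24}=\hat t([c,y])$. This is $1$ because $[c,y]\in\Z(G)$. The claim follows since $r\nmid24$.

(b) Let $\Delta\leq\fA$ be generated by $F$ and the image of $L\langle x,y\rangle$. Rescale $\deg$ so that it maps $\Delta$ onto $\ZZ$. Let $\Delta_0$ be its kernel and $f=\deg F$. Squares in $\Delta_0$ are inner, so they are induced by $\bG(t)$. Thus $\Delta_0$ acts on $X(\bG(t))$ through a finite $2$-group, and $t\in X(\bG(t))^{\Delta_0}\otimes\mathbb Q_r/\ZZ_r$. Some element of $X(\bG(t))^{\Delta_0}$ is therefore orthogonal to no coroot outside $\bG(t)$. It defines a $\Delta_0$-stable parabolic subgroup $\bL\bU$ of $\bK$.

For $i\in\ZZ$ put $\bU_i=\gamma(\bU)$, where $\gamma\in\Delta$ has degree $i$. Let
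\[\mathbf Y=\Bigl\{(g_i\bU_i)\in\prod_{i\in\ZZ}\bK/\bU_i\ \Bigm|\ g_i^{-1}g_{i+1}\in\bU_i\bU_{i+1},\ \ g_{i+f}\bU_{i+f}=F(g_i\bU_i)\Bigr\}.\]
This is the Deligne--Lusztig variety for $\prod_{i=0}^{f-1}\bL\bU_i\leq\bK^f$ and the endomorphism $(g_0,\dots,g_{f-1})\mapsto(g_1,\dots,g_{f-1},F(g_0))$. The parabolic subgroup $(\bL\bU)^f$ would give the usual variety for $\R_\bL^\bK$. The centralizer of the label of $\psi$ lies in $\bL^*$, so the choice of parabolic subgroup does not matter \cite[Theorem~7.2]{BDR}. Hence the multiplicities $n_j$ of $\chi\times\overline\psi$ in $H^j_c(\mathbf Y)$ satisfy $\sum(-1)^jn_j=\pm1$.

An element $\gamma\in L\langle x,y\rangle$ acts on the perfection of $\mathbf Y$, and so on its cohomology, by $(g_i\bU_i)\mapsto(\gamma(g_{i-\deg\gamma})\bU_i)$. This is compatible with the action of $K\times L$, and $l\in L$ acts as $(l,l)$. On the isotypic component of $\chi\times\overline\psi$ in $H_c^j(\mathbf Y)$ we can write $x=P_x\otimes T_x$ and $y=P_y\otimes T_y$, with $T_x,T_y$ of size $n_j$. By \eqref{pairing}, $[T_x,T_y]$ is the scalar $\kappa=\langle x,y\rangle_\psi/\langle x,y\rangle_\chi$. So $\kappa^{n_j}=1$ for all $j$, and $\kappa=1$.
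\end{proof}

\begin{theorem}\label{local}
Let $(\bM,\mu)$ be an $r$-pair of $\bK$, and $(x,y)$ an admissible couple over $K$ stabilizing $\bK$, $\bM$ and $\mu$. Then
\[\tau\bigl(\cE(K,(\bM,\mu));x,y\bigr)=\tau\bigl(\Irr(\N_K(\bM,\mu)\mid\mu);x,y\bigr).\]
\end{theorem}
\begin{proof}
We use induction on $\dim\bK$. If $\bK(t)\neq\bK$, then neither side changes on replacing $\bK$ by $\bK(t)$, by Lemma~\ref{jordan}(b). If $\bK(t)=\bK$, then neither side changes on replacing $\mu$ by $\zeta$, by Lemma~\ref{jordan}(a). So we may assume that $\mu=\zeta$.

We claim that $\Irr(\fb)$ is the union of the series of the $r$-pairs $(\bM,\hat t\zeta)$ for $t\in\Z(\bM^*)^F_r$. These series lie in $\fb$ by Lemma~\ref{blocks}. Conversely, let $\chi=\pm\R_{\bK(t)}^\bK(\hat t\xi)\in\Irr(\fb)$, for some $r$-element $t$. It has height zero, $\xi$ has the same defect, and $\bl_r(\xi)^K=\fb$. So a maximal Brauer pair of $\bl_r(\xi)$ is one of $\fb$. After conjugation it is $(Q,\bl_r(\zeta))$, and Lemma~\ref{series} gives the claim.

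Similarly, the characters of the Brauer correspondent $\fb'$ are those lying over the $\hat t\zeta$. By Lemmas~\ref{gauge} and \ref{series}, the difference $\tau(\Irr(\fb);x,y)-\tau(\Irr(\fb');x,y)$ is a sum over the classes of pairs $(\bM,\hat t\zeta)$ that are stable under $x$ and $y$. Each term is the difference of the two sides of the theorem for that pair, with $x,y$ adjusted to fix it.

The terms with $\bK(t)\neq\bK$ vanish by the first paragraph. The other terms are all equal to the term for $t=1$. The sum is zero by Proposition~\ref{abel} for the prime $r$, so this term is zero too.
\end{proof}

We can now compare $\ell$-blocks.

\begin{cor}\label{compare}
Let $B$ be an $\ell$-block of $G$ with defect group $D$. Let $U\leq\Z(D)$ be stable under $\C_\fA(F)_{B,D}$, and suppose that $\bH=\C_\bG(U)$ is one of the groups $\bK$. Let $b$ be a block of $H$ with defect group $D$ and $b^G=B$. Assume that there is a set $\cP$ of pairs which are $r$-pairs of both $\bG$ and $\bH$, such that
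\begin{enumerate}
\item the union of their series in $G$ is $\Irr_0(B)$, and the union of their series in $H$ is $\Irr_0(b)$;
\item any element of $\C_\fA(F)$ that sends a member of $\cP$ into $\cP$ normalizes $U$.
\end{enumerate}
Let $B'$ be the Brauer correspondent of $B$ in $N=\N_G(U)$. Then $\tau(\Irr_0(B);x,y)=\tau(\Irr_0(B');x,y)$ for every admissible couple over $G$ stabilizing $B$ and $D$.
\end{cor}
\begin{proof}
Since $D\C_G(D)\leq H\lhd N$, the block $B'$ is the only one covering $b$, and $N_b/H$ is an $\ell'$-group. So $\Irr_0(B')=\Irr(N\mid\Irr_0(b))$. By (b), members of $\cP$ that are $G$-conjugate are $N$-conjugate. Hence $\Irr_0(B)$ and $\Irr_0(B')$ are partitioned into the sets $\cE(G,(\bM,\mu))$ and $\Irr(N\mid\cE(H,(\bM,\mu)))$ respectively, indexed by the same classes of pairs. These classes are permuted by $x$ and $y$, and only the stable ones contribute.

Given a stable class, multiply $x$ and $y$ by elements of $N$ so that they fix $(\bM,\mu)$. Put $N_0=\N_G(\bM,\mu)\leq N$. The contribution for $G$ is $\tau(\Irr(N_0\mid\mu);x,y)$ by Theorem~\ref{local}. By Lemma~\ref{gauge} and Theorem~\ref{local} for $\bH$, the contribution for $N$ is
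\[\frac1{|N_0:N_0\cap H|}\sum\tau\bigl(\Irr(N_0\cap H\mid\mu);x',y'\bigr),\]
summed over the couples over $N_0\cap H$ in $xN_0\times yN_0$, taken modulo $N_0\cap H$. By Lemma~\ref{gauge} this is the same number.
\end{proof}

\section{Characters of height zero}\label{s5}
We now show that Corollary~\ref{compare} applies to every block with non-abelian defect groups when $\ell$ is good for $\bG$.

\subsection{Degrees and Jordan decomposition}
Let $\rk_i$ denote the multiplicity of $\Phi_{e\ell^i}$ in the order polynomial of a group. Let $\chi\in\cE(K,s)$ and $\bC=\C^\circ_{\bK^*}(s)$. Jordan decomposition attaches to $\chi$ an orbit of unipotent characters $\chi_u$ of $C$. Let $d_i(\chi)=d_i(\chi_u)$ be the multiplicity of $\Phi_{e\ell^i}$ in the order polynomial of $\bC$ divided by the degree polynomial of $\chi_u$. If $\ell$ is good for $\bC$ and prime to $|\C_{\bK^*}(s):\bC|$, then
\begin{equation}\label{defect}
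\bigl(|K|/\chi(1)\bigr)_\ell=\prod_{i\geq0}\Phi_{e\ell^i}(q)_\ell^{\,d_i(\chi)}.
\end{equation}

We use the generalized Harish-Chandra theory of unipotent characters \cite{BMM}. If $\chi_u$ lies in the series of the $e\ell^i$-cuspidal pair $(\bL,\lambda)$, then $d_i(\chi_u)=\rk_i\Z^\circ(\bL)$. In particular, Lusztig induction of unipotent characters from $e\ell^i$-split Levi subgroups preserves $d_i$.

A {\bf datum} for $\bK$ is a triple $\fd=(s,\bL,\lambda)$, where $s\in K^*$ is semisimple, $(\bL,\lambda)$ is a unipotent $m$-cuspidal pair of $\bC$, and $\bS^*:=\Z^\circ(\bL)_{\Phi_m}\neq1$. Let $\cE(K,\fd)$ be the set of characters in $\cE(K,s)$ attached to constituents of $\R_\bL^\bC(\lambda)$. Put
\[W_\fd=\N_C(\bL)/L,\qquad Q^*=\Z^\circ(\bL)^F_r,\qquad\bM^*=\C_{\bK^*}(Q^*).\]
By (L1) and (L2), $\C^\circ_{\bM^*}(s)=\bL$ and $\Z(\bM^*)^F_r=Q^*$. The torus $\Z^\circ(\bL)/\Z^\circ(\bM^*)$ has no rational $r$-element other than $1$, so $\Z^\circ(\bM^*)_{\Phi_m}=\bS^*$. Let $\bM\leq\bK$ be dual to $\bM^*$, and put
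\[\bS=\Z^\circ(\bM)_{\Phi_m},\qquad\bM^\sharp=\C_\bK(\bS).\]
When $\ell$ is good, $\bM^\sharp$ is $\ell$-local by (L2).

\begin{lem}\label{data}
Let $\mu\in\cE(M,s)$ be attached to $\lambda$.
\begin{enumerate}
\item The character $\mu^\sharp=\pm\R_\bM^{\bM^\sharp}(\mu)$ is irreducible.
\item If $r\nmid|W_\fd|$, then $(\bM,\mu)$ is an $r$-pair, and $\cE(K,\fd)$ is the union of the series of these pairs for the possible $\mu$.
\item If $r$ divides $|W_\fd|$, then $\bG$ is classical. Moreover $\bl_\ell(\mu^\sharp)^K$, and every $\ell$-block meeting $\cE(K,\fd)$, contains a character with $d_{k+1}>0$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The centralizer of $s$ in $\C_{\bK^*}(\bS^*)$ has identity component $\bL$. Its rational points act on $Q^*$ through an $r'$-group, and they centralize $\Omega_1(Q^*)$, which lies in $\bS^*$ by (L3). So they lie in $\bM^*$, and \cite[8.27]{CE04} applies.

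Take a regular embedding $\w\bK$, and $\w\mu\in\Irr(\w M\mid\mu)$. Jordan decomposition sends $\R_{\w\bM}^{\w\bK}(\w\mu)$ to $\pm\R_\bL^\bC(\lambda)$. In classical types this is \cite[4.7.2]{GM}. In type $\mathsf E_n$ we have $m\in\{5,7,10,14,20\}$, so all components of $\C_\bG(\bS)$ have type $\mathsf A$, and the statement holds because $\w\mu$ is uniform.

(b) We have $s_r\in Q^*$. Also $\lambda$ has central $r$-defect \cite[4.3]{CE94}, so $(|M|/\mu(1))_r=|Q^*|=|\Z(\bM)^F|_r$. By duality $\N_K(\bM,\mu)/M$ is a section of $\N_{\C_{K^*}(s)}(\bL)/L$, which is an $r'$-group. So $(\bM,\mu)$ is an $r$-pair, and so is $(\w\bM,\w\mu)$. Now
\[\operatorname{Res}^{\w K}_K\R_{\w\bM}^{\w\bK}(\w\mu)=\sum_\mu\R_\bM^\bK(\mu),\qquad \operatorname{Ind}^{\w K}_K\R_\bM^\bK(\mu)=\sum_{\w\mu}\R_{\w\bM}^{\w\bK}(\w\mu).\]
By Lemma~\ref{series}, two terms of either sum are equal or have no common constituent. So nothing cancels, and the claim follows from the statement for $\w\bK$.

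(c) As $r\geq11$, the group $\bG$ is classical. In each factor of $\bC$, the $m$-series is obtained by adding $w$ hooks or cohooks of some length $h\mid2m$ to a fixed core. The group $W_\fd$ embeds in the product of the groups $(\ZZ/2h)\wr\mathfrak S_w$. So $w\geq r>\ell$ in some factor. Replace $\ell$ of these hooks or cohooks by one of length $\ell h$. Since $\Phi_m(X^\ell)=\Phi_{m\ell}(X)$, the hook formula shows that the resulting member of the series has $d_{k+1}>0$.

By (a) and Lemma~\ref{blocks}, the constituents of $\R_{\w\bM}^{\w\bK}(\w\mu)$ lie in one $\ell$-block. It covers the blocks meeting $\cE(K,\fd)$, and by the restriction formula above it covers $\bl_\ell(\mu^\sharp)^K$. This gives (c).
\end{proof}

Following \cite{CE94}, we split a connected reductive group as $\bK=\bK_a\bK_b$. Here $\bK_a$ is generated by $\Z^\circ(\bK)$ and the rational components $\mathsf A_n(\epsilon q^f)$ with $\epsilon q^f\equiv1\bmod\ell$, which we call components of {\bf type $a$}. The group $\bK_b$ is the product of the other components, so $\ell\nmid|\Z(\bK_b)^F|$. Inside a component of type $a$, the components of any reductive subgroup of maximal rank are again of type $a$.

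\begin{lem}\label{const}
Let $(\bL,\lambda)$ be a unipotent $m$-cuspidal pair of $\bC$, and let $\bL\leq\bC'\leq\bC$ be connected reductive with $\bC'_b\leq\bL$. Assume that for each $0\leq i\leq k$ there is an $e\ell^i$-split Levi subgroup $\bC_i$ of $\bC$ with $\bL\leq\bC_i\leq\bC'$. Then each of $d_0,\dots,d_k$ takes a single value on all constituents of $\R_\bL^\bC(\lambda)$ and $\R_\bL^{\bC'}(\lambda)$.
\end{lem}
\begin{proof}
Induction from $\bC_i$ to $\bC$ or $\bC'$ preserves $d_i$. So it suffices to show that $d_i$ is constant on the $m$-series of $(\bL,\lambda)$ in $\bC_i$. Its members differ only on components $\mathsf A_n(\epsilon q^f)$ of type $a$.

For a primitive $e\ell^i$-th root of unity $\xi$, the order $h_i$ of $\epsilon\xi^f$ is a power of $\ell$, and $h_i\mid h_k$. By the hook formula, a partition contributes to $d_i$ its $h_i$-weight, up to a constant. Partitions in one $m$-series have the same $h_k$-core. So they have the same $h_i$-core, and the same $h_i$-weight.
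\end{proof}

\subsection{Blocks at good primes}
Assume that $\ell$ is good for $\bG$. Let $B$ be an $\ell$-block of $G$ with defect group $D$. Consider the tori
\[\mathbf Z_Q=\Z^\circ(\C_\bG(Q)),\qquad Q\text{ abelian},\quad\Z(D)\leq Q\leq D,\]
and let $\delta_i$ be the maximum of $\rk_i\mathbf Z_Q$.

\begin{prop}\label{heights}
Let $V\leq\Z(D)$ and $\bK=\C_\bG(V)$. Let $b$ be a block of $K$ with defect group $D$.
\begin{enumerate}
\item Every $\chi\in\Irr(b)$ satisfies $d_i(\chi)\leq\delta_i$ for all $i$. It has height zero if and only if equality holds for all $i$.
\item For fixed $i$, the Sylow $\Phi_{e\ell^i}$-tori of those $\mathbf Z_Q$ with $\rk_i\mathbf Z_Q=\delta_i$ are conjugate under $\C_G(\Z(D))$.
\item If $D$ is non-abelian, then $\delta_i>0$ for some $i\geq1$.
\end{enumerate}
\end{prop}
\begin{proof}
Up to a power of the variable, the degree polynomial of $\chi$ divided by the order polynomial of $\bK$ is a combination of the inverse order polynomials of maximal tori $\bT$ with ${}^*\R_\bT^\bK(\chi)\neq0$. So one such torus has $\rk_i\bT\geq d_i(\chi)$. Let $\bL$ be the centralizer in $\bK$ of its Sylow $\Phi_{e\ell^i}$-torus. By Lemma~\ref{blocks}, some block of $L$ induces $b$. After conjugation $\Z(\bL)^F_\ell\leq D$. Then $\Z^\circ(\bL)\leq\mathbf Z_Q$ for $Q=\Z(\bL)^F_\ell\Z(D)$, and so $d_i(\chi)\leq\delta_i$.

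By \eqref{defect}, the rest of (a) amounts to
\begin{equation}\label{order}
|D|=\prod_i\Phi_{e\ell^i}(q)_\ell^{\,\delta_i}.
\end{equation}
To prove this and (b), we take $V=\Z(D)$. The subgroup $K_aK_b$ has $\ell'$-index in $K$, and $K_a\cap K_b$ is an $\ell'$-group. So $D=(D\cap K_a)\times(D\cap K_b)$. The centre of the second factor lies in $\Z(\bK_b)^F$. Hence $D\leq K_a$.

Let $\Irr(b)\subseteq\cE_\ell(K,s)$ with $s$ an $\ell'$-element, and let $\bC_s$ be the connected centralizer of $s$ in $(\bK^*)_a$. Each $\bL=\C_\bG(Q)$ contains $\bK_b$ and has a block inducing $b$. By Lemma~\ref{blocks} we can choose $\bL^*$ to contain $s$, and then $\Z^\circ(\bL^*)\leq\bC_s$. So $\delta_i\leq\rk_i\bC_s$.

All components of $\bC_s$ have type $a$, so its unipotent characters form one $e$-series. Characters of $\cE(K,s)$ attached to one $e$-series lie in $\w K$-conjugate blocks \cite[\S3]{CE99}; see also \cite{En}. Hence $b$ contains some $\chi\in\cE(K,s)$ with $\chi_u$ trivial on $C_s$. This character has $d_i(\chi)\geq\rk_i\bC_s$. Therefore $d_i(\chi)=\delta_i=\rk_i\bC_s$ for all $i$. It has the largest defect in $b$, which proves \eqref{order}.

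The duals of the tori in (b) are now Sylow $\Phi_{e\ell^i}$-tori of $\bC_s$, and so are conjugate. Thus the centralizers in $\bK$ of the tori in (b) are conjugate. Each of these tori is the Sylow $\Phi_{e\ell^i}$-torus of the centre of its centralizer, so (b) follows.

Finally, $(\mathbf Z_Q)^F_\ell$ is conjugate to a subgroup of $D$. If $\delta_i=0$ for all $i\geq1$, then one of these abelian groups has order $|D|$ by \eqref{order}. This gives (c).
\end{proof}

Suppose that $D$ is non-abelian. We now choose $k\geq1$ maximal with $\delta_k>0$, which fixes $m$ and then $r$. We call the tori in Proposition~\ref{heights}(b) for $i=k$ {\bf extremal}.

\begin{theorem}\label{good}
All extremal tori have the same Sylow $\ell$-subgroup $U\neq1$ of rational points. The hypotheses of Corollary~\ref{compare} hold for $B$ and $U$.
\end{theorem}
\begin{proof}
We begin with two observations.

\smallskip
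(1) {\it Let $\fd$ be a datum for $\bG$, and put $U=\bS^F_\ell$ and $\bH=\C_\bG(U)$. Then $\fd$ is a datum for $\bH$, and each of $d_0,\dots,d_k$ is constant on $\cE(G,\fd)\cup\cE(H,\fd)$.}

Since $\bM^\sharp\leq\bH$, the first statement is clear. Suppose that a rational component $\bH_1$ of $\bH$ is not contained in $\bM^\sharp$. Then $\bS=\Z^\circ(\bM^\sharp)_{\Phi_m}$ contains a non-trivial $\Phi_m$-torus of $\bH_1$. So $1\neq U\cap H_1\leq\Z(\bH_1)^F$, and $\bH_1$ has type $a$. Thus $\bH_b\leq\bM^\sharp$.

By duality and Lemma~\ref{const} with $\bC'=\bC\cap\bH^*$, it remains to find $e\ell^i$-split Levi subgroups of $\bG$ between $\bM^\sharp$ and $\bH$. The group $U$ is elementary abelian, because $\Phi_m(q)_\ell=\ell$. So $\bH$ is $e$-split by (L3). This suffices in type $\mathsf E_n$, where $k=1$.

In classical types, $\bM^\sharp$ is isogenous to $\prod_j\mathrm{GL}_{n_j}(\epsilon q^{e_0\ell^k})\times\bG'$, with $\bG'$ of the same classical family, apart from a split central torus. Here $(\epsilon,e_0)$ is $(1,e)$ for odd $e$ and $(-1,e/2)$ for even $e$. The group $U$ is generated by the scalars of order $\ell$ in the linear or unitary factors. The subgroups $\prod_j\mathrm{GL}_{n_j\ell^{k-i}}(\epsilon q^{e_0\ell^i})\times\bG'$ are as required.

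\smallskip
(2) {\it Let $\bK$ and $b$ be as in Proposition~\ref{heights}, and $\psi\in\Irr_0(b)$. Then $\psi\in\cE(K,\fd)$ for a datum $\fd$. For any such datum, $r\nmid|W_\fd|$ and $\bS$ is $K$-conjugate to an extremal torus.}

The datum exists and $\rk_k\bS=\delta_k$, because $d_k(\psi)=\delta_k>0$. As $\delta_{k+1}=0$, Lemma~\ref{data}(c) gives $r\nmid|W_\fd|$. So $\psi$ lies in the series of some $(\bM,\mu)$, and $\bl_\ell(\mu^\sharp)^K=b$ by Lemma~\ref{blocks}. After conjugation $\Z(\bM^\sharp)^F_\ell\leq D$. Then $\bS\leq\mathbf Z_Q$ for $Q=\Z(\bM^\sharp)^F_\ell\Z(D)$, so $\bS$ is extremal.

\smallskip
Now let $\chi\in\Irr_0(B)$. By (2) it lies in the series of an $r$-pair $(\bM,\mu)$ coming from a datum. Define $U$ and $\bH$ as in (1), and put $b=\bl_\ell(\mu^\sharp)^H$. Then $b^G=B$ and $\cE(H,(\bM,\mu))\subseteq\Irr(b)$. By (1) and \eqref{defect}, these characters have defect at least that of $\chi$. So they have height zero, and after conjugation in $G$ the block $b$ has defect group $D$. In particular $U\leq\Z(D)$.

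By (2) for $\bH$, the torus $\bS$ is $H$-conjugate to an extremal torus. All extremal tori are conjugate under $\C_G(\Z(D))\leq H$. So they all have Sylow $\ell$-subgroup $U$. Thus $U$ depends only on $D$, and it is stable under $\C_\fA(F)_D$. Any two blocks of $H$ with defect group $D$ that induce $B$ are conjugate under $\N_G(D)$. So we may use the same $b$ for all $\chi$.

Let $\cP$ be the set of $r$-pairs of $\bH$ that come from data and whose series meet $\Irr_0(b)$. By (2) their series in $H$ cover $\Irr_0(b)$, and we have just seen that their series in $G$ cover $\Irr_0(B)$. Let $(\bM,\mu)\in\cP$. Then $\bS^F_\ell=U$ by (2), which gives hypothesis (b) of the corollary. It also gives $\C_\bG(\bS)\leq\bH$. So the datum is one for $\bG$, with the same $\bM$ and $\bM^\sharp$.

As $\bl_\ell(\mu^\sharp)^G=b^G=B$, Lemma~\ref{data} shows that $(\bM,\mu)$ is an $r$-pair of $\bG$. Its two series lie in $B$ and $b$. By (1) and Proposition~\ref{heights}(a), they consist of characters of height zero. This gives hypothesis (a).
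\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}
We treat the one bad prime that occurs, then pass from couples to the trace condition, and finally review the simple groups.

\subsection{The prime $5$ in type $\mathsf E_8$}
\begin{prop}\label{E8}
Let $G=\mathsf E_8(q)$ and $\ell=5\nmid q$. Let $B$ be a non-principal block with non-abelian defect group $D$. Then $q>2$ and $D$ is not a Sylow subgroup. The hypotheses of Corollary~\ref{compare} hold with $k=1$ and $U=\Z(D)\cap[D,D]$.
\end{prop}
\begin{proof}
Take $z\in U$ of order $5$ and put $\bH=\C_\bG(z)$. Then $z$ is central in $[\bH,\bH]$, so it lies in the product of the components of type $\mathsf A_4$. Every subsystem $\mathsf A_4$ of $\mathsf E_8$ is orthogonal to another one. Hence $\bH$ has type $\mathsf A_4\mathsf A_4$, and $z$ generates the centre of both factors. Since $F(z)=z$, we have $\bH=\bH_a$.

For a semisimple $5'$-element $s\in H^*$, the group $\bC'=\C_{\bH^*}(s)$ is a Levi subgroup. Its dual $\bH(s)$ has only one unipotent block \cite{CE94}. By \cite{BDR}, $\cE_5(H,s)$ is a single block, and a Sylow subgroup of $H(s)$ is a defect group. Choose such a block $b$ with defect group $D\leq H(s)$ and $b^G=B$. Then $\Irr(B)\subseteq\cE_5(G,s)$ by \cite{BrMi}, and $s\neq1$ by Brauer's third main theorem.

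So $\bH(s)$ is proper, and its Weyl group has order divisible by $5$. Thus $\bH(s)=\bH_1\bL_2$, where $\bH_1$ is one factor of $\bH$ and $\bL_2$ is a proper Levi subgroup of the other. Both factors are therefore $F$-stable, of the form $\mathrm{SL}_5(\epsilon q)$ with $5\mid q-\epsilon$. It follows that $e\leq2$, that $q>2$, and that $|D|<|H|_5$. As $[D,D]\leq H_1$, we get $U=\Z(H_1)=\langle z\rangle$.

Let $\langle z^*\rangle=\Z(\bH^*)$ and $\bC=\C_{\bG^*}(s)$, so that $\bC'=\C_\bC(z^*)$. By the same argument $\langle z^*\rangle$ is characteristic in a Sylow $5$-subgroup of $C'$. That subgroup is therefore Sylow in $C$. Hence $|D|=|C|_5$ and $\rk_i\bC'=\rk_i\bC$ for all $i$.

We claim that $\bC'$ is $e$-split in $\bC$. Its centre $\mathbf Z=\Z(\bL_2^*)$ is a torus containing $z^*$ and $s$. If $\rk_1\mathbf Z=0$, then $z^*\in\mathbf Z_{\Phi_e}$ and the claim follows. Otherwise $\mathbf Z=\bL_2^*$ is a $\Phi_m$-torus, where $m=5e$. Some power $s_0$ of $s$ then has as its order a primitive prime divisor of $q^m-1$. By (L3) for this prime, $\C_{\bG^*}(s_0)$ has a non-trivial central $\Phi_m$-torus. This torus centralizes $\bC'$, so it is $\mathbf Z$. In this second case $\bC=\bC'$.

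Let $\cX$ be the set of $\chi\in\cE_5(G,s)$ with $d_i(\chi)=\rk_i\bC$ for $i=0,1$. For $5$-elements $t$, the centralizers of $st$ in $\bG^*$ and $\bH^*$ are connected, and $5$ is good for them. So \eqref{defect} applies. It shows that $\cX$ is the set of characters in $\cE_5(G,s)$ with $(|G|/\chi(1))_5=|D|$, and that the same conditions on $d_0,d_1$ describe $\Irr_0(b)$.

We show that $\cX$ lies in one block, by an argument of Hiss \cite{Hi}. Let $\chi\in\cX\cap\cE(G,st)$. The centralizer of a Sylow $\Phi_e$-torus of $\C_\bC(t)$ is a torus, because $e\leq2$. So $\chi_u$ lies in the principal $e$-series, and hence in the principal block \cite[4.4]{CE94}. Let $d^1$ denote multiplication by the characteristic function of the $5'$-elements. Then $\langle\chi_u,d^1(1)\rangle\neq0$ by \cite[3.25]{Na}. The semisimple character $\chi_s\in\cE(G,s)$ satisfies
\[d^1\chi_s=\pm\frac1{|C|}\sum_{\bT^*\leq\bC}|T^*|_{5'}\sum_{t'\in T^*_5}\R_{\bT^*}^\bG(st').\]
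Collecting the terms with $t'$ conjugate to $t$ gives $\langle\chi,d^1\chi_s\rangle=\pm\langle\chi_u,d^1(1)\rangle\neq0$. So $\chi$ lies in the block of $\chi_s$. Therefore $\cX=\Irr_0(B)$.

For the datum of a character in $\cX$ or in $\Irr_0(b)$, the torus $\bS^*$ is a Sylow $\Phi_m$-torus of $\bC$. After conjugation it lies in $\bC'$. It then contains a maximal torus of $\bH_1^*$, hence $z^*$. So $\C_{\bG^*}(\bS^*)\leq\bH^*$, and we have a datum for both $\bG$ and $\bH$. Apply Lemma~\ref{const} to $\C_{\bC'}(t)\leq\C_\bC(t)$, with $\bC_0=\C_{\bC'}(t)$ and $\bC_1=\bL$. With Lemma~\ref{data}(b), this shows that the resulting set $\cP$ of $r$-pairs satisfies hypothesis (a).

Finally, $U$ is determined by any $(\bM,\mu)\in\cP$. If $\rk_1\mathbf Z=0$, then $U=\bS^F_5$. Otherwise $\bM$ is a torus and $\bC=\bC'$. Then $\bH_1$ is generated by the root subgroups whose coroots are killed by the $5'$-part of $\mu$, and $U=\Z(\bH_1)$. This gives hypothesis (b).
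\end{proof}

\subsection{Non-commuting automorphisms}\label{noncomm}
\begin{prop}\label{LieTC}
Let $\bG$ be simple and simply connected, of type $\mathsf B_n$, $\mathsf C_n$, $\mathsf D_n$ ($n\geq5$) or $\mathsf E_n$, and let $5\leq\ell\nmid q$. Every $\ell$-block $B$ of $G$ with non-abelian defect group $D$ satisfies the trace condition.
\end{prop}
\begin{proof}
First let $G=\mathsf E_8(q)$, $\ell=5$ and $B$ principal. By Proposition~\ref{E8}, $B$ is the only block of maximal defect. So $\Irr_0(B)=\Irr_{5'}(G)$, and likewise for every subgroup containing $\N_G(D)$. As $\Out(G)$ is cyclic, the equivariant bijection of the inductive McKay condition \cite{CS13} gives the trace condition.

Since the Sylow $\ell$-subgroups are non-abelian, $\Phi_{e\ell}$ divides the order polynomial of $\bG$. In type $\mathsf E_n$ with $q=2$ this forces $G=\mathsf E_8(2)$ and $\ell=5$, and then $B$ is principal by Proposition~\ref{E8}. So in all remaining cases Theorem~\ref{good} or Proposition~\ref{E8} provides $U$. All automorphisms of $G$ come from $\C_\fA(F)$. Hence $N=\N_G(U)$ is a proper $\Aut(G)_{B,D}$-stable subgroup containing $\N_G(D)$.

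Let $\alpha,\beta\in\cA$ with $[\alpha,\beta]\in\cI$, and lift them to $\C_\fA(F)$. We have $\Out(G)=\mathrm{Diag}\rtimes E$, where $E$ is abelian and $\mathrm{Diag}$ is the group of outer diagonal automorphisms. Let $c\in\mathrm{Diag}$ be the class of $[\alpha,\beta]$.

If $c=1$, then $\alpha,\beta$ are induced by an admissible couple over $G$. Corollary~\ref{compare} and Lemma~\ref{crit} with $J=G$ give \eqref{TC}. If $c$ generates $\mathrm{Diag}$, we can change $\alpha$ and $\beta$ modulo $\cI$ so that their classes lie in $E$. This brings us back to $c=1$.

In the remaining case $\bG=\mathrm{Spin}_{2n}$, $q$ is odd, $|\mathrm{Diag}|=4$, and $c$ is induced by $\mathrm{SO}_{2n}^F$. The group $\langle\alpha,\beta\rangle$ acts non-trivially on $\mathrm{Diag}\cong\Z(G)$ and fixes the central character of $B$. So $B$ is trivial on the kernel of $\bG\to\mathrm{SO}_{2n}$. It is thus a block of a subgroup of index $2$ in $\mathrm{SO}_{2n}^F$, on which $\mathrm{SO}_{2n}^F$ acts by inner automorphisms of the algebra. It is therefore covered by two blocks $B_1,B_2$, both isomorphic to $B$. They are interchanged by multiplication with $\omega\circ\mathrm n$, where $\omega$ is the quadratic character of $\mathbb F_q^\times$.

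Let $\wh\bG=\mathrm{GSpin}_{2n}\times\mathbb G_{\mathrm m}$. Then $\wh G=J\times Z$, where $Z$ is a central $\ell$-group and $J/G$ is an $\ell'$-group. The blocks $B_1\otimes\omega$ and $B_2\otimes\omega$ of $J$ are permuted by $\alpha$ and $\beta$, and they are interchanged by $\iota$. The automorphism $\iota$ is trivial on $\bG$ and commutes with $\alpha$ and $\beta$. After multiplying $\alpha$ and $\beta$ by $\iota$ where necessary, both stabilize $B_J=B_1\otimes\omega$. Their commutator is induced by an element of $J$. So we obtain an admissible couple $(x,y)$ for $\wh\bG$ with $[x,y]\in J$.

The block $B_J\otimes\cO Z$ of $\wh G$ has defect group $D\times Z$. It has the same extremal tori as $B$, hence the same $U$. Apply Theorem~\ref{good} and Corollary~\ref{compare} to it, and divide by $|\Irr(Z)^{x,y}|$. This gives the hypothesis of Lemma~\ref{crit}, and \eqref{TC} follows.
\end{proof}

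\subsection{End of the proof}
Let $\ell\geq5$, and let $S$ be a non-abelian simple group of order divisible by $\ell$. We check the hypothesis of Theorem~\ref{red}.

The inductive AM-condition holds for alternating groups and for groups of Lie type in characteristic $\ell$ \cite[\S8]{Sp}. It holds for the sporadic groups and for the groups of type $\mathsf A$ with exceptional Schur multiplier \cite{Br}. It holds for the other linear and unitary groups by \cite{Ru2}, which builds on \cite{CS15} and \cite{BS}.

Every remaining $S$ is the Tits group, or a group of Lie type other than $\mathsf A$ in characteristic different from $\ell$. Its Schur multiplier is a $\{2,3\}$-group. The Sylow $\ell$-subgroup of $\Out(S)$ consists of field automorphisms and is central. So $(*)$ holds, and blocks with abelian defect groups satisfy the trace condition by Proposition~\ref{abelTC}.

If some block has non-abelian defect groups, then $\ell$ divides the order of the Weyl group. So $S$ has type $\mathsf B_n$, $\mathsf C_n$, $\mathsf D_n$ ($n\geq5$) or $\mathsf E_n$, possibly twisted. It is not ${}^2\mathsf E_6(2)$, whose Sylow $\ell$-subgroups are abelian. Its universal covering group is therefore $\bG^F$ with $\bG$ simply connected, and Proposition~\ref{LieTC} applies. Theorem~\ref{main} now follows from Theorem~\ref{red}. \qed

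\end{document}
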